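\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\tw}{\operatorname{tw}}

\title{Treewidth of 3-manifolds and maps of nonzero degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A closed, orientable 3-manifold $\M$ dominates another one, $\N$, if there is a map $\M\to\N$ of nonzero degree. We consider the problem of bounding the complexity of $\N$ by that of $\M$ alone, with no reference to the degree or to the geometry of either manifold.

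First, we solve this problem for the treewidth. There is a universal constant $C$ such that
\[
\tw(\N)\le C\,(\tw(\M)+1)
\]
whenever $\M$ dominates $\N$. No further assumption on the two manifolds is needed.

Second, we deduce that the Heegaard genus of a non-Haken manifold is bounded by a universal linear function of the Heegaard genus of any manifold dominating it. This covers degree-one maps, as well as branched and unbranched coverings with any number of sheets.
\end{abstract}

\noindent{\em 2020 Mathematics Subject Classification}: 57Q15; 57K30, 57K32, 55M25, 05C83.

\medskip
\noindent{\em Keywords and phrases}: computational 3-manifold topology, treewidth, Heegaard genus, mapping degree, JSJ decomposition, layered triangulations, brambles.

\section{Introduction}

If a closed, orientable 3-manifold $\M$ admits a map of nonzero degree onto $\N$, then $\N$ is expected to be the simpler of the two. The Betti numbers and the simplicial volume \cite{Gromov} confirm this expectation. Invariants defined by an optimal \emph{decomposition} are much harder to compare, because a map does not carry a decomposition of $\M$ to one of $\N$.

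The classical instance is the Heegaard genus $\g$. A question going back to Haken and Waldhausen asks whether $\g(\N)\le\g(\M)$ when the degree is one; see \cite{Li}. For higher degrees this inequality fails, even for finite coverings \cite{Shalen}. What remains is the following problem: \emph{is the complexity of $\N$ bounded in terms of the complexity of $\M$, independently of the map?}

The earlier answers known to us restrict either the map or the geometry. Li \cite{Li} proves $\g(\N)\le\g(\M)$ for certain degree-one maps that pinch a knot exterior to a solid torus. Rieck and Rubinstein \cite{RR} prove $\g(\N)\le4\g(\M)-3$ for double covers with $\M$ non-Haken. For hyperbolic $\N$, Biringer and Souto \cite{BS} bound $\g(\N)$ in terms of the rank of $\pi_1(\N)$ and a lower bound on the injectivity radius. This gives a bound for degree-one maps that depends on the geometry of $\N$.

In this article we measure complexity by the \emph{treewidth} $\tw(\M)$, the least treewidth of the dual graph of a triangulation of $\M$. This parameter governs the running time of many algorithms on 3-manifolds \cite{BD,BMS}, and it is closely tied to the Heegaard genus \cite{HS,HSW}. For the treewidth the problem has a complete answer.

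\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. If $\M$ and $\N$ are closed, connected, orientable $3$-manifolds and there is a map $\M\to\N$ of nonzero degree, then $\tw(\N)\le C(\tw(\M)+1)$.
\end{theorem}

In particular, passing to a finite or branched cover never improves the treewidth by more than a universal factor. Together with the inequalities of \cite{HS,HSW}, Theorem~\ref{thm:main} also solves the problem for the Heegaard genus of non-Haken targets.

\begin{theorem}\label{thm:genus}
There is a constant $C'$ such that $\g(\N)\le C'(\g(\M)+1)$ whenever $\M$ and $\N$ are as in Theorem~\ref{thm:main} and $\N$ is irreducible and non-Haken.
\end{theorem}

Our constants are large, so nothing follows about the exact inequality $\g(\N)\le\g(\M)$. Nor do we bound the Heegaard genus of Haken targets.

\medskip

The proof compares both manifolds with a graph $G$ built from the geometric decomposition of $\N$. This graph is defined in Section~\ref{sec:prelim}, along with the necessary background.

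In Section~\ref{sec:upper} we turn a tree decomposition of $G$ into a triangulation of $\N$. Here we follow Maria and Purcell \cite{MP} in starting from a triangulation of the thick part, and Husz\'ar and Spreer \cite{HS} in joining Seifert fibered blocks by layered tetrahedra. The additional step is to simplify all boundary tori along the given tree decomposition.

In Section~\ref{sec:lower} we bound the treewidth of $G$ by that of $\M$. We straighten the map in the manner of Gromov and Thurston \cite{Gromov,Thurston}. Area estimates for separating surfaces are a familiar source of lower bounds \cite{BCW,GG,Lackenby}. We use them to show that the local degree of a set of tetrahedra with small boundary is constant on most of $G$. If $G$ has large treewidth, these constants add up along a decomposition of $\M$ and force the degree to vanish. Section~\ref{sec:proofs} combines the two bounds.

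\section{Preliminaries}\label{sec:prelim}

All constants, including those hidden by $O(\cdot)$, are universal.

\subsection{Graphs}

Graphs are finite and may have loops and parallel arcs. We speak of \emph{nodes} and \emph{arcs} in graphs, and keep the words \emph{vertex} and \emph{edge} for triangulations.

\paragraph*{Treewidth.}
A \emph{tree decomposition} of $G$ assigns a set of nodes of $G$, called a \emph{bag}, to each node of a tree. The two ends of each arc must share a bag, and the bags containing a given node must form a nonempty subtree. The \emph{treewidth} $\tw(G)$ is the least $k$ such that there is a tree decomposition with bags of size at most $k+1$.

A \emph{bramble} is a family of connected sets of nodes, any two of which intersect or are joined by an arc. Its \emph{order} is the least size of a set meeting all of its members.

\begin{theorem}[Seymour--Thomas \cite{ST}]\label{thm:bramble}
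Every nonempty graph $G$ has a bramble of order $\tw(G)+1$.
\end{theorem}

\begin{theorem}[Markov--Shi \cite{MS}]\label{thm:split}
In any simple graph $G$ one can replace every node by a tree, distributing its arcs among the nodes of that tree, so that the result has maximum degree at most three and treewidth at most $\tw(G)+1$.
\end{theorem}

\paragraph*{Carvings.}
For a set $A$ of nodes, $\delta(A)$ denotes the set of arcs with exactly one end in $A$. A \emph{carving} of $G$ is a rooted tree whose leaves are the nodes of $G$ and whose other nodes have two children each. For a node $x$ of the carving, $A_x$ is the set of leaves descending from $x$.

\begin{lemma}[Bienstock \cite{Bienstock}]\label{lem:carving}
A graph $G$ of maximum degree at most four has a carving with $|\delta(A_x)|\le4(\tw(G)+1)$ for all $x$.
\end{lemma}

\subsection{Triangulations and Heegaard splittings}

A \emph{triangulation} of a compact 3-manifold is obtained by gluing faces of tetrahedra in pairs; self-identifications are allowed. Its \emph{dual graph} has a node for each tetrahedron and an arc for each gluing. For closed, orientable $\M$ we use the following inequalities, due to Husz\'ar and Spreer \cite{HS} and to Husz\'ar, Spreer and Wagner \cite{HSW}, respectively:
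\begin{align}
\tw(\M)&\le4\g(\M),\label{eq:hs}\\
\g(\M)&<24(\tw(\M)+1)\quad\text{if $\M$ is irreducible and non-Haken.}\label{eq:hsw}
\end{align}

\paragraph*{Chains.}
We call the one-vertex, two-triangle triangulation of the torus \emph{standard}. Layering a tetrahedron on a standard boundary torus flips one edge and leaves a standard torus. Any gluing map between two standard boundary tori is realized, up to isotopy, by layering finitely many tetrahedra in succession and then gluing simplicially \cite{JR}. We call these tetrahedra a \emph{chain}. The dual graph of a chain is a path of double arcs.

We also use the standard fact that any triangulation of the boundary of a compact 3-manifold extends to the whole manifold.

\subsection{Geometric decompositions}

A \emph{decomposition} of a closed, orientable 3-manifold $\N$ is a family $\J$ of disjoint tori that cuts $\N$ into \emph{pieces} of two kinds. A piece is either a Seifert fibered space with nonempty boundary, or its interior is a complete hyperbolic manifold of finite volume. In the second case we regard the boundary tori as lying at infinity, so that each cusp $T\times[0,\infty)$ is compactified by $T\times\{\infty\}$.

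The tori lift to the universal cover $\widetilde\N$. If they are incompressible, their lifts are \emph{planes} that cut $\widetilde\N$ into \emph{chambers}. These are the arcs and nodes of a tree on which $\pi_1(\N)$ acts. The next statement combines geometrization (see \cite{AFW}) with the acylindricity of the JSJ splitting \cite{WZ}.

\begin{theorem}\label{thm:jsj}
There is an integer $\kappa\ge1$ such that every closed, orientable, prime $3$-manifold $\N$ satisfies one of the following.
\begin{enumerate}[(i)]
\item $\N$ has a decomposition into at most two Seifert fibered pieces.
\item $\N$ is aspherical and has a decomposition along incompressible tori such that only the identity of $\pi_1(\N)$ fixes $2\kappa+1$ consecutive arcs of the dual tree.
\end{enumerate}
\end{theorem}

Case (i) takes care of Seifert fibered spaces and Sol manifolds. In case (ii) we use the JSJ tori, of which there are none if $\N$ is hyperbolic.

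\paragraph*{Thick parts.}
We need the theorem of J\o rgensen and Thurston in the local form proved by Kobayashi and Rieck. They triangulate a neighborhood of the thick part one Voronoi cell at a time.

\begin{theorem}[Kobayashi--Rieck \cite{KR}]\label{thm:thick}
There are constants $0<r\le1$ and $K\ge1$ such that every orientable hyperbolic $3$-manifold $Y$ of finite volume contains a compact submanifold $X_Y$ and a finite set $V_Y\subset X_Y$ with the following properties.
\begin{enumerate}[(a)]
\item The closure of $Y\setminus X_Y$ is a disjoint union of solid tori and of one horospherical neighborhood of each cusp.
\item Balls of radius $r$ about points of $X_Y$ are embedded, and distinct points of $V_Y$ are at distance at least $r$.
\item $X_Y$ has a triangulation with an at most $K$-to-one assignment $\tau\mapsto v(\tau)\in V_Y$ such that each tetrahedron $\tau$ lies within distance $r$ of $v(\tau)$.
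\end{enumerate}
\end{theorem}

For each boundary torus of $X_Y$ we choose a tetrahedron with a face on that torus, and call it the \emph{anchor} of the torus.

\begin{definition}\label{def:graph}
The graph $G=G(\N,\J)$ has a node for each Seifert fibered piece, and a node for each point of $V_Y$ for every hyperbolic piece $Y$. Two points of $V_Y$ are adjacent if their distance is at most $2r$. In addition, each torus of $\J$ gives an arc between the \emph{representatives} of its two sides. A side in a Seifert fibered piece is represented by that piece. A side that is a cusp of $Y$ is represented by $v(\tau)$, where $\tau$ is the anchor of the corresponding boundary torus of $X_Y$.
\end{definition}

\section{Triangulations from decompositions}\label{sec:upper}

This section proves the first of the two comparisons.

\begin{prop}\label{prop:upper}
For every decomposition $\J$ of $\N$ we have $\tw(\N)=O(\tw(G(\N,\J))+1)$.
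\end{prop}

The boundary tori of $X_Y$ may have many triangles, so we cannot afford to treat any of them all at once. Instead we simplify them region by region.

\subsection{Simplifying a boundary region}

Take a set of triangles in the boundary of a triangulated 3-manifold, and glue them along all edges that they share. The result is a compact surface whose interior embeds in the boundary. We call its components \emph{regions}.

\begin{lemma}\label{lem:collar}
Let $R$ be a region in a boundary torus, with $t$ triangles and $\ell$ boundary edges. By attaching at most $10t$ tetrahedra along $R$, we can replace $R$ by a region with the same boundary edges and at most $13\ell$ triangles if $\ell>0$, or at most six triangles if $\ell=0$. The homeomorphism type of the $3$-manifold does not change.
\end{lemma}

\begin{proof}
Choose a spanning tree of the dual graph of $R$. The edges that it does not cross form a graph whose complement is an open disk. Repeatedly delete interior vertices of degree one, and call the remaining graph $L$. It is connected and contains $\partial R$, and its complement is still an open disk.

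Suppose that $L$ has $b$ interior vertices of degree at least three, which we call branch vertices. The edges of $L$ outside $\partial R$ form $e$ paths, with ends at branch vertices or on $\partial R$. We have $\chi(R)=b-e+1$ and $3b\le2e$, and hence $e\le3(1-\chi(R))$. Since $R$ has genus at most one, $\chi(R)\ge-\ell$. So the disk, with each path counted as a single side wherever it occurs, has
\[
s=\ell+2e\le7\ell+6
\]
sides. This is at most $13\ell$ if $\ell>0$.

Choose a height function on $R$ that vanishes exactly on $\partial R$ and at the branch vertices. Attach the part of an outer collar that lies below this function. This does not change the homeomorphism type.

Above a path with $p$ edges we see a polygon with $p+1$ sides, its top being a single new edge. Above the disk we see a ball whose top is an $s$-gon. Triangulate each of these polygons by coning from an interior point, and then do the same with the ball. The new region has $s$ triangles. The number of new tetrahedra is $t+s+2\sum(p+1)\le10t$, because $s\le3t$ and $e\le\sum p\le3t/2$.
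\end{proof}

There are only finitely many triangulations of the torus with at most six triangles. So when $\ell=0$, a further collar with $O(1)$ tetrahedra makes the torus standard.

\subsection{Assembling the pieces}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $k=\tw(G)+1$, and let $X$ be the disjoint union of the triangulated manifolds $X_Y$. We regard the solid tori of Theorem~\ref{thm:thick}(a) as additional Seifert fibered pieces. Then $\N$ is obtained by gluing $X$ and the Seifert fibered pieces along tori.

Form a graph whose nodes are the tetrahedra of $X$ and the Seifert fibered pieces. It has an arc for each face gluing in $X$ and an arc for each gluing torus, with anchors standing in for the boundary tori of $X$. This graph has treewidth $O(k)$. Indeed, in a tree decomposition of $G$ we may replace each point $v$ by the tetrahedra $\tau$ with $v(\tau)=v$, and the solid tori only add leaves.

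\paragraph*{Blocks.}
Subdivide the arcs to make the graph simple, apply Theorem~\ref{thm:split}, and contract again the trees that do not come from Seifert fibered pieces. In this way each Seifert fibered piece is replaced by a tree with nodes of degree at most three. We realize a node of degree $j$ by the product of a $j$-holed sphere with a circle.

The handles, crosscaps and exceptional fibers of the piece are still missing. To include them, subdivide one arc leaving the tree by a node of degree three, and attach a pendant tree there. The nodes of the pendant tree are realized by products of a pair of pants or a one-holed torus with a circle, by orientable circle bundles over a M\"obius band, and by solid tori. With suitable gluing maps, these \emph{blocks} reassemble the piece.

Only finitely many homeomorphism types of blocks occur. Fix a triangulation with standard boundary tori for each of them. We now have a graph $H$ of maximum degree at most four and treewidth $O(k)$, whose nodes are the blocks and the tetrahedra of $X$. By Lemma~\ref{lem:carving} it has a carving with $|\delta(A_x)|\le c$ for all $x$, where $1\le c=O(k)$.

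\paragraph*{Boundary tori.}
For a node $x$ of the carving, let $\ell_x$ count the edges of $\partial X$ for which exactly one of the two adjacent boundary triangles belongs to a tetrahedron in $A_x$. Walking around such an edge inside $X$, we cross a gluing in $\delta(A_x)$. Hence $\ell_x\le3c$.

Process the carving from the leaves to the root. At a leaf, take the boundary triangles of its tetrahedron, if it is one. At any other node, take the triangles handed on by the two children. Apply Lemma~\ref{lem:collar} to every region formed by these triangles. If a region is a whole torus, make it standard and say that it \emph{closes} at $x$. Hand the triangles of all other new regions on to the parent.

The regions handed on by $x$ have $\ell_x$ boundary edges in total, and so at most $39c$ triangles. Thus every node receives $O(c)$ triangles and creates $O(c)$ tetrahedra. At the end all boundary tori of $X$ are standard. Inserting a chain for each gluing torus, we obtain a triangulation of $\N$.

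\paragraph*{A tree decomposition.}
Place each tetrahedron of $X$ or of a block at its leaf, and each tetrahedron created above at the node that created it. A \emph{connection} is either a face gluing between placed tetrahedra or a chain, possibly an empty one. It joins at most four placed tetrahedra, its \emph{ends}. Its \emph{route} is the smallest subtree of the carving that contains the nodes at which its ends are placed.

We claim that every node $x$ lies on $O(c)$ routes. Gluings inside a block stay at one leaf, and gluings that involve a created tetrahedron stay at one node or join a node to its child. The arcs of $H$ routed through $x$, apart from loops, belong to $\delta(A_y)$ with $y$ equal to $x$ or to a child of $x$. This accounts for the gluings of $X$.

The route of a chain is contained in the route of the corresponding arc of $H$, together with at most two paths, each running from an anchor up to the node where its torus closes. If such a path contains $x$, then one of the $O(c)$ triangles received by $x$ lies on that torus. This proves the claim.

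Let the bag at $x$ consist of the tetrahedra placed at $x$ and the ends of all connections whose route contains $x$. For each chain, attach a path of further bags at some node of its route. Each of them holds two consecutive tetrahedra of the chain (or its only one) and the ends of the chain. This is a tree decomposition of the dual graph with bags of size $O(c)=O(k)$.
\end{proof}

\section{Brambles versus degree}\label{sec:lower}

Throughout this section, $\N$ and $\J$ are as in Theorem~\ref{thm:jsj}(ii), and $G=G(\N,\J)$. We fix a triangulation $\tri$ of a closed, connected, oriented 3-manifold $\M$ and a map $f\colon\M\to\N$, where $\N$ is oriented.

\begin{prop}\label{prop:lower}
If $\deg f\ne0$ and the dual graph of $\tri$ has treewidth $k$, then $\tw(G)=O(k+1)$.
\end{prop}

\subsection{Straightening}

We first make the image of every triangle one-dimensional outside a bounded part of the decomposition.

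\begin{lemma}\label{lem:straight}
After a homotopy of $f$, one can declare for each triangle $t$ of $\tri$ at most $3\kappa$ tori of $\J$ and at most $3\kappa+1$ Seifert fibered pieces to be \emph{active}, so that the following hold.
\begin{enumerate}[(a)]
\item On a subdisk of $t$, possibly empty, $f$ parametrizes the projection $\Delta(t)$ of a geodesic triangle to a hyperbolic piece. The ideal vertices of $\Delta(t)$, if any, correspond to active tori.
\item The rest of $t$ is mapped into the union of the active tori, the active pieces, and finitely many piecewise smooth curves.
\item Over the interiors of the hyperbolic pieces, these curves are geodesics and $f|_t$ is piecewise smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\N$ is aspherical, it suffices to construct a map $\widetilde\M\to\widetilde\N$ that is equivariant with respect to $f_*$. Note that $\pi_1(\N)$ is torsion-free and that the chambers are contractible. Send the vertices equivariantly to interior points of chambers.

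\paragraph*{Edges.}
Suppose that the ends of an edge are sent to $p$ and $q$. Let $P_1,\dots,P_n$ be the planes separating $p$ from $q$, in order. The \emph{window} of the edge at $P_i$ consists of the marked plane $P_i$, the planes $P_j$ with $|j-i|\le\kappa$, the point $p$ if $i\le\kappa$, and the point $q$ if $i>n-\kappa$.

If an element of $\pi_1(\N)$ preserves a window, then its square fixes a point of $\widetilde\N$ or $2\kappa+1$ consecutive arcs of the dual tree. The element is therefore trivial. So we can assign to every window a point of its marked plane, equivariantly. This gives \emph{crossing points} $p_i\in P_i$. Put $p_0=p$ and $p_{n+1}=q$.

Join $p_i$ to $p_{i+1}$ by a curve in their common chamber that depends equivariantly on the chamber and on the unordered pair of points. In a Seifert fibered chamber any such choice will do. In a hyperbolic chamber, replace each of the two points that lies on a plane by the corresponding parabolic point, and take the geodesic between the results. At an ideal end this geodesic converges to a point of the plane at infinity, which we join to the crossing point by a Euclidean segment.

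\paragraph*{Triangles.}
The chambers of the three vertices span a tripod in the dual tree, possibly with legs of length zero. On each leg, declare the $\kappa$ planes nearest to the center to be active, or all of them if there are fewer. Each plane on a leg is crossed by two edges of the triangle. If the plane is not active, these two edges have the same window there, and hence the same crossing point.

For each plane of the tripod, cut the triangle along a segment joining the two crossings. Map this segment into the plane, by a constant map if the plane is not active. The triangle falls into a central polygon and further polygons along the legs. The boundary of each polygon is mapped into a single chamber. We extend the map over the polygons as follows.
\begin{itemize}
\item If a non-central polygon meets no active plane, its two sides along the edges trace the same curve. Extend the map within that curve.
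\item If any other polygon belongs to a Seifert fibered chamber, extend the map within the chamber and declare the chamber active. This happens at most $3\kappa+1$ times.
\item In a remaining non-central polygon, the chamber is hyperbolic and the two sides along the edges contain the same geodesic. They differ only inside active planes. Extend the map within these two curves and the active planes.
\item For a central polygon in a hyperbolic chamber, the three geodesics bound a geodesic triangle. Use this triangle, and complete the extension within the adjacent planes of the tripod, which are active. A degenerate triangle counts as a curve.
\end{itemize}
We do this for one triangle in each orbit. The active tori and pieces are the images of the active planes and chambers. Finally, the map extends over the tetrahedra because $\widetilde\N$ is contractible.
\end{proof}

\subsection{Local degrees}

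From now on $f$ is as in Lemma~\ref{lem:straight}. Let $A$ be a set of tetrahedra of $\tri$. We identify $\delta(A)$ with a set of triangles. Around each edge of $\tri$, pair the two triangles that bound each interval of tetrahedra in $A$. This turns $\delta(A)$ into a closed oriented surface $\Sigma_A$, whose components have total genus at most $|\delta(A)|$.

For $y\notin f(\Sigma_A)$, let $u_A(y)\in\mathbb{Z}$ be the local degree at $y$ of the restriction of $f$ to the tetrahedra in $A$. The function $u_A$ is locally constant, and its change along a path is the intersection number of that path with $f|_{\Sigma_A}$, up to sign. Moreover, $u_{A\cup B}=u_A+u_B$ almost everywhere in the hyperbolic pieces for disjoint $A$ and $B$, and at all points of $\N$ where the three functions are defined. Inside the hyperbolic pieces, the total variation of $u_A$ is bounded by the area of the triangles $\Delta(t)$, $t\in\delta(A)$, counted with multiplicity. Each of them has area at most $\pi$.

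The next lemma transfers these functions to $G$.

\begin{lemma}\label{lem:values}
There is a constant $C_1$ such that one can assign to every set $A$ of tetrahedra a set $S_A$ of nodes of $G$, and an integer-valued function $m_A$ on the remaining nodes, with the following properties.
\begin{enumerate}[(a)]
\item $|S_A|\le C_1|\delta(A)|$, and $m_A$ is constant on each component of $G-S_A$.
\item If $A\cap B=\emptyset$, then $m_{A\cup B}=m_A+m_B$ wherever all three are defined.
\item If $A$ contains all tetrahedra, then $m_A$ is identically $\deg f$.
\item If $A$ is a single tetrahedron, then $m_A$ is nonzero at no more than $C_1$ nodes.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=|\delta(A)|$. Call a torus or a piece active if it is active for some triangle in $\delta(A)$. There are $O(c)$ of these. A small universal constant $\eta>0$ is fixed in the course of the proof.

\paragraph*{Seifert fibered pieces.}
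If a Seifert fibered piece $Z$ is not active, then $f(\Sigma_A)$ meets its interior only in finitely many curves. These do not separate it. We let $m_A(Z)$ be the constant value of $u_A$ on their complement.

\paragraph*{Hyperbolic pieces.}
For $v\in V_Y$, let $B_v\subset\HH$ be the ball of radius $3r$ about a lift of $v$. Let $E_v$ be the total area in $B_v$ of all lifts of the triangles $\Delta(t)$, $t\in\delta(A)$. The preimage of $V_Y$ in $\HH$ is $r$-separated, so each point of $\HH$ is within $3r$ of only $O(1)$ of its points. Hence $\sum_vE_v=O(c)$. Call $v$ \emph{light} if $E_v<\eta$. All but $O(c)$ points are light.

By the $L^1$ Poincar\'e inequality on $B_v$, the lift of $u_A$ equals some integer outside a subset of $B_v$ of volume at most $C_0E_v$, for a constant $C_0$. Let $\beta$ be the volume of a ball of radius $r/2$, and require $C_0\eta<\beta/3$. For light $v$ this integer is then unique, and we call it $m_A(v)$.

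If two light points are at distance at most $2r$, suitable lifts of their balls share a ball of radius $r/2$. So they have the same value. Likewise, three exceptional sets cannot cover a ball of radius $r/2$, which gives (b) at these nodes. At the Seifert fibered nodes (b) is immediate, and (c) is clear at all nodes.

\paragraph*{Cusps.}
Consider a cusp whose torus in $\J$ is not active. Write the cusp as $T\times[0,\infty)$, where $T\times\{0\}\subset\partial X_Y$ and the second coordinate is distance. Far out in the cusp, $f(\Sigma_A)$ consists of finitely many vertical rays. So $u_A$ is constant there off these rays; we call this constant the \emph{far value}.

Call the cusp \emph{quiet} if, in addition, its representative $v$ is light and the triangles $\Delta(t)$, $t\in\delta(A)$, have total area less than $\eta$ in $T\times[0,r]$. Since the cusps are disjoint, the area condition fails for only $O(c)$ of them. We claim that
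\begin{equation}\label{eq:claim}
\text{the far value differs from $m_A(v)$ for at most $c$ quiet cusps.}
\end{equation}

Fix a quiet cusp. Some point of $T\times\{0\}$ is within $r$ of $v$. Let $D\subset T$ be the Euclidean disk of radius $r/2$ about it. Then $D\times[0,r]$ lifts into $B_v$. By the coarea inequality and averaging, there is a generic $s\in[0,r]$ with two properties:
\begin{itemize}
\item the closed curves in $\Sigma_A$ that map to $T\times\{s\}$ have images of total length less than $4\eta/r$;
\item the subset of $D\times\{s\}$ on which $u_A\ne m_A(v)$ has area less than $4C_0\eta/r$.
\end{itemize}
By Theorem~\ref{thm:thick}(b), the flat torus $T\times\{s\}$ has systole at least $2r/3$. The area of $D\times\{s\}$ is at least $r^2/12$. We fix $\eta$ small enough for the following to hold. The image of each of the curves lies in an embedded round disk of radius at most its length, and there is a generic point $y\in D$ such that $(y,s)$ lies outside all these disks and $u_A(y,s)=m_A(v)$.

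Choose a large generic $s'$, and let $F\subset\Sigma_A$ be the compact subsurface that maps to $T\times[s,s']$. Project its image to $T$. Its boundary curves at level $s'$ map to points, and those at level $s$ map into the small disks. Cap them off within these points and disks. This gives a map from a closed oriented surface to $T$. Computed at $y$, its degree is
\[
\pm\bigl(u_A(y,s')-u_A(y,s)\bigr),
\]
the difference between the far value and $m_A(v)$. If this is nonzero, then $F$ has a component of positive genus, since every map from a sphere to a torus has degree zero. The subsurfaces $F$ for different cusps are disjoint, and $\Sigma_A$ has total genus at most $c$. This proves \eqref{eq:claim}.

\paragraph*{The set $S_A$.}
Let $S_A$ consist of
\begin{itemize}
\item the active Seifert fibered pieces and the points that are not light;
\item both ends of the arc of each active torus;
\item the representatives of the cusps that violate the area condition, and of the at most $c$ exceptions in \eqref{eq:claim}.
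\end{itemize}
Then $|S_A|=O(c)$.

Consider a torus of $\J$ whose arc has both ends outside $S_A$. Neither the torus nor an adjacent Seifert fibered piece is active. So $f(\Sigma_A)$ meets a neighborhood of the torus only in finitely many curves, and $u_A$ is constant on the rest of this neighborhood. This constant is the value of $m_A$ at both ends of the arc: by definition on a Seifert fibered side, and by the choice of $S_A$ on a cusp side. The other arcs of $G$ were treated above, so (a) holds.

\paragraph*{A single tetrahedron.}
Let $A=\{\tau\}$. Lift $f|_\tau$ to $\widetilde\N$, and let $\tilde u$ be its local degree function. It has compact support, and $u_A$ is obtained by summing it over the fibers of the covering.

Suppose that a Seifert fibered piece is active for none of the four faces of $\tau$. Then $\tilde u$ is constant, off some curves, in the interior of each chamber above that piece. The chambers are not compact, so this constant is zero. Hence $m_A$ is nonzero at only $O(1)$ Seifert fibered nodes.

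In the hyperbolic chambers, the support of $\tilde u$ has finite volume and its total variation is at most $4\pi$. The linear isoperimetric inequality of $\HH$ gives $\int|\tilde u|\le2\pi$ over these chambers. So also $\int|u_A|\le2\pi$ over the hyperbolic pieces. The balls of radius $r/2$ about the points of the sets $V_Y$ are embedded and disjoint. A light point with $m_A(v)\ne0$ contributes at least $2\beta/3$ to this integral. There are thus at most $3\pi/\beta$ such points, which proves (d).
\end{proof}

\subsection{Adding up along a carving}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Put $c=4(k+1)$. By Lemma~\ref{lem:carving}, the dual graph of $\tri$ has a carving with $|\delta(A_x)|\le c$ for all $x$. Suppose that $\tw(G)\ge3C_1c$. By Theorem~\ref{thm:bramble}, $G$ then has a bramble such that any set of at most $3C_1c$ nodes is avoided by one of its members.

For each node $x$ of the carving, the members avoiding $S_{A_x}$ all lie in one component of $G-S_{A_x}$. Let $m(x)$ be the value of $m_{A_x}$ on this component.

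If $x$ is a leaf, some member avoids both $S_{A_x}$ and the at most $C_1$ nodes where $m_{A_x}$ is nonzero. So $m(x)=0$. If $x$ has children $y$ and $z$, some member avoids $S_{A_x}\cup S_{A_y}\cup S_{A_z}$, and Lemma~\ref{lem:values}(b) gives $m(x)=m(y)+m(z)$. By induction, $m$ vanishes at the root. But there it equals $\deg f$, by Lemma~\ref{lem:values}(c). This contradiction shows that $\tw(G)<12C_1(k+1)$.
\end{proof}

\section{Treewidth and Heegaard genus under domination}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $\N$ be prime (or the 3-sphere, which is Seifert fibered). In case (i) of Theorem~\ref{thm:jsj}, the graph $G$ has at most two nodes, so $\tw(\N)=O(1)$ by Proposition~\ref{prop:upper}. In case (ii), apply Proposition~\ref{prop:lower} to a triangulation of $\M$ of least treewidth. Together with Proposition~\ref{prop:upper} this gives
\[
\tw(\N)=O(\tw(G)+1)=O(\tw(\M)+1).
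\]

In general, write $\N=\N_1\#\cdots\#\N_n$ with prime summands. There are degree-one maps $\N\to\N_i$, so $\M$ dominates every $\N_i$. It remains to check that $\tw(\N)\le\max_i\tw(\N_i)+O(1)$.

In a triangulation of $\N_i$ of least treewidth, choose one tetrahedron. Keeping its boundary, subdivide it into $O(1)$ tetrahedra, two of which are disjoint and lie in its interior. Use these to form the connected sum of $\N_i$ with $\N_{i-1}$ and with $\N_{i+1}$, where they exist. In the tree decomposition for $\N_i$, replace the chosen tetrahedron by its subdivision. Join consecutive tree decompositions through a new bag that contains both subdivisions. All bags then have size at most $\max_i\tw(\N_i)+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
By \eqref{eq:hsw}, Theorem~\ref{thm:main} and \eqref{eq:hs},
\[
\g(\N)<24(\tw(\N)+1)\le24\bigl(C(4\g(\M)+1)+1\bigr).\qedhere
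\]
\end{proof}

\begin{remark}
The treewidth of 3-manifolds is unbounded \cite{HSW}. The identity map therefore shows that the linear growth in Theorem~\ref{thm:main} cannot be improved. It also follows that no class of manifolds of bounded treewidth dominates all closed, orientable 3-manifolds.
\end{remark}

\begin{remark}
For $\N$ as in Theorem~\ref{thm:jsj}(ii), the dual graph of the JSJ decomposition is a minor of $G$. By Proposition~\ref{prop:lower}, its treewidth is $O(\tw(\M)+1)$ for every $\M$ that dominates $\N$. For $\M=\N$ and sufficiently complicated gluing maps, a bound of this kind is due to Husz\'ar and Spreer \cite{HSjsj}.
\end{remark}

\begin{remark}
For Haken $\N$, Theorem~\ref{thm:main} and \eqref{eq:hs} still give $\tw(\N)=O(\g(\M)+1)$. This does not bound $\g(\N)$, since Haken manifolds of bounded treewidth can have arbitrarily large Heegaard genus \cite{HS}. Removing the non-Haken assumption from Theorem~\ref{thm:genus} would need a different argument.
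\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AFW} M.~Aschenbrenner, S.~Friedl, and H.~Wilton. \emph{3-Manifold Groups}. European Mathematical Society, 2015.
\bibitem{BCW} D.~Bachman, D.~Cooper, and M.~E. White. Large embedded balls and Heegaard genus in negative curvature. \emph{Algebr. Geom. Topol.} 4, 2004.
\bibitem{Bienstock} D.~Bienstock. On embedding graphs in trees. \emph{J. Combin. Theory Ser. B} 49, 1990.
\bibitem{BS} I.~Biringer and J.~Souto. Thick hyperbolic 3-manifolds with bounded rank. arXiv:1708.01774.
\bibitem{BD} B.~A. Burton and R.~G. Downey. Courcelle's theorem for triangulations. \emph{J. Combin. Theory Ser. A} 146, 2017.
\bibitem{BMS} B.~A. Burton, C.~Maria, and J.~Spreer. Algorithms and complexity for Turaev--Viro invariants. \emph{J. Appl. Comput. Topol.} 2, 2018.
\bibitem{Gromov} M.~Gromov. Volume and bounded cohomology. \emph{Publ. Math. IH\'ES} 56, 1982.
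\bibitem{GG} M.~Gromov and L.~Guth. Generalizations of the Kolmogorov--Barzdin embedding estimates. \emph{Duke Math. J.} 161, 2012.
\bibitem{HS} K.~Husz\'ar and J.~Spreer. 3-Manifold triangulations with small treewidth. \emph{Proc. SoCG}, 2019. arXiv:1812.05528.
\bibitem{HSjsj} K.~Husz\'ar and J.~Spreer. On the width of complicated JSJ decompositions. \emph{Proc. SoCG}, 2023.
\bibitem{HSW} K.~Husz\'ar, J.~Spreer, and U.~Wagner. On the treewidth of triangulated 3-manifolds. \emph{J. Comput. Geom.} 10, 2019.
\bibitem{JR} W.~Jaco and J.~H. Rubinstein. Layered-triangulations of 3-manifolds. arXiv:math/0603601.
\bibitem{KR} T.~Kobayashi and Y.~Rieck. A linear bound on the tetrahedral number of manifolds of bounded volume (after J\o rgensen and Thurston). \emph{Contemp. Math.} 560, 2011.
\bibitem{Lackenby} M.~Lackenby. Heegaard splittings, the virtually Haken conjecture and property $(\tau)$. \emph{Invent. Math.} 164, 2006.
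\bibitem{Li} T.~Li. Heegaard genus, degree-one maps, and amalgamation of 3-manifolds. \emph{J. Topol.} 15, 2022.
\bibitem{MP} C.~Maria and J.~S. Purcell. Treewidth, crushing and hyperbolic volume. \emph{Algebr. Geom. Topol.} 19, 2019.
\bibitem{MS} I.~L. Markov and Y.~Shi. Constant-degree graph expansions that preserve treewidth. \emph{Algorithmica} 59, 2011.
\bibitem{RR} Y.~Rieck and J.~H. Rubinstein. Invariant Heegaard surfaces in manifolds with involutions and the Heegaard genus of double covers. \emph{Comm. Anal. Geom.} 17, 2009.
\bibitem{ST} P.~D. Seymour and R.~Thomas. Graph searching and a min-max theorem for tree-width. \emph{J. Combin. Theory Ser. B} 58, 1993.
\bibitem{Shalen} P.~B. Shalen. Hyperbolic volume, Heegaard genus and ranks of groups. \emph{Geom. Topol. Monogr.} 12, 2007.
\bibitem{Thurston} W.~P. Thurston. \emph{The Geometry and Topology of Three-Manifolds}. Lecture notes, Princeton University, 1978--80.
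\bibitem{WZ} H.~Wilton and P.~Zalesskii. Profinite properties of graph manifolds. \emph{Geom. Dedicata} 147, 2010.
\end{thebibliography}

\end{document}
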